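\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathbf i}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\HH}{\mathrm H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\bmm}{\mathbf m}
\newcommand{\bth}{{\boldsymbol\theta}}

\title{\bf Relative Reshetikhin-Turaev invariants and Dehn fillings of fundamental shadow links: a universal bound}
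\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wong and Yang's Volume Conjecture for the relative Reshetikhin-Turaev invariants of every pair $(M,L)$ whose complement is a fundamental shadow link complement, provided that each cone angle in $[0,2\pi]$ is less than $10^{-5}$ times the length of the corresponding meridian in the cusp. In earlier results the threshold depends on the link and is not explicit. It follows that Chen and Yang's Volume Conjecture holds for every closed or cusped manifold obtained from any fundamental shadow link complement by filling slopes of length at least $10^6$, however much volume is lost in the filling. This covers all two-bridge links with at least two twist regions and at least $10^6$ crossings in each. It also settles the conjecture for every orientable $3$-manifold with an ideal triangulation whose edges all have valence at least $10^6$.
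\end{abstract}

\section{Introduction}

Wong and Yang \cite{WY} conjectured that the relative Reshetikhin-Turaev invariants of a pair $(M,L)$ detect the volume and the Chern-Simons invariant of the hyperbolic cone metrics on $M$ that are singular along $L$. They proved this for pairs obtained by integral surgery from a fundamental shadow link, when the cone angles lie below an unspecified threshold depending on the pair. Later work reached the cone angle $2\pi$ for fillings that are long enough in terms of the link.

We replace these thresholds by one explicit inequality, which is checked at each cusp separately and is the same for all fundamental shadow links. See Theorem \ref{main}. Its consequences for the conjectures of Chen and Yang \cite{CY} are Theorem \ref{CY} for closed and cusped manifolds, Theorem \ref{links} for links in $S^3$, and Theorem \ref{boundary} for manifolds with totally geodesic boundary.

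\subsection{A universal range for the Volume Conjecture}

Throughout, $r$ is odd, $\ii=\sqrt{-1}$, the invariants are evaluated at $q=e^{2\pi\ii/r}$, and the colors lie in $\{0,2,\dots,r-3\}$.

\begin{conjecture}[{\cite[Conjecture 1.1]{WY}}]\label{VC}
Let $L=L_1\cup\dots\cup L_n$ be a framed hyperbolic link in a closed oriented $3$-manifold $M$, and let $\bmm^{(r)}$ be colorings of $L$ with $\theta_i=|2\pi-\lim_r 4\pi m^{(r)}_i/r|$. Suppose $M_{L_\bth}$ is a hyperbolic cone structure on $M$ with cone angle $\theta_i$ along $L_i$. Then
$$\lim_{r\to\infty}\frac{4\pi}{r}\log\RT_r(M,L,\bmm^{(r)})=\Vol(M_{L_\bth})+\ii\,\CS(M_{L_\bth})\mod \ii\pi^2\mathbb Z.$$
\end{conjecture}

A fundamental shadow link complement is a union of regular ideal octahedra, so its cusp tori are tiled by squares. We give these squares side $1$, and the \emph{length} of a slope means its Euclidean length in this metric (compare \cite{CT,IK}). It is given by the combinatorial formula (\ref{length}) and is always at least $1$.

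\begin{theorem}\label{main}
Suppose $M\smallsetminus L$ is homeomorphic to a fundamental shadow link complement, and let $\ell_i$ be the length of the meridian of $L_i$. If $\bth\in[0,2\pi]^n$ satisfies
\begin{equation}\label{hyp}
\theta_i<10^{-5}\,\ell_i\qquad\text{for } i=1,\dots,n,
\end{equation}
then the complete structure on $M\smallsetminus L$ deforms to a cone structure $M_{L_\bth}$, and Conjecture \ref{VC} holds for it.

More precisely, let $\bmm^{(r)}$ be as in Conjecture \ref{VC}, let $M^{(r)}$ be the cone manifold with angles $|2\pi-4\pi(m^{(r)}_i+1)/r|$, and put $\kappa_i=\min\{m^{(r)}_i+1,\,r-1-m^{(r)}_i\}$. Then
\begin{equation}\label{formula}
\RT_r(M,L,\bmm^{(r)})=\frac{\omega_r}{\sqrt{\mathbb T}}\prod_{i:\,\theta_i=2\pi}\big(1-e^{\kappa_i\HH(\gamma_i)}\big)\;e^{\frac r{4\pi}\left(\Vol(M^{(r)})+\ii\CS(M^{(r)})\right)}\Big(1+O\Big(\frac1r\Big)\Big).
\end{equation}
Here $\mathbb T$ is the adjoint twisted Reidemeister torsion (\ref{torsion}) and $\HH(\gamma_i)$ is the logarithmic holonomy of the framing of $L_i$, both taken in $M^{(r)}$. The number $\omega_r^4=\pm1$ is independent of $r$, and the coefficient of the exponential is bounded away from $0$ and $\infty$.
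\end{theorem}

In (\ref{formula}) the Chern-Simons invariant is lifted to $\mathbb R$ continuously in the angles, and the formula specifies the branch of the logarithm in Conjecture \ref{VC}. From now on $M_{L_\bth}$ denotes the structure provided by the theorem.

\begin{theorem}\label{CY}
Let $X$ be obtained from a fundamental shadow link complement by Dehn filling some or all of the cusps along slopes of length at least $10^6$. Then $X$ is hyperbolic and
$$\lim_{r\to\infty}\frac{2\pi}{r}\log\TV_r(X)=\Vol(X).$$
If $X$ is closed and $\mathrm{Tor}(X)$ is its adjoint twisted Reidemeister torsion, then with $\omega_r$ as above
$$\RT_r(X)=\frac{\omega_r}{\sqrt{\mathrm{Tor}(X)}}\;e^{\frac r{4\pi}\left(\Vol(X)+\ii\CS(X)\right)}\Big(1+O\Big(\frac1r\Big)\Big).$$
\end{theorem}

\subsection{Relationship with earlier work}

Since $\ell_i\geqslant1$, Theorem \ref{main} contains \cite[Theorem 1.2]{WY}, with ``sufficiently small'' replaced by ``less than $10^{-5}$'' for all pairs at once. The leading coefficient for small angles was found in \cite{WY2}. Pandey and Wong \cite{PW} allowed rational surgeries, and reached all cone angles less than $\pi$ for sufficiently large surgery coefficients.

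The closest results are two recent ones. Shen \cite{Sh} proved that for each fundamental shadow link complement $N$ there is a constant $P_0(N)$ such that Chen and Yang's conjecture holds for the closed integral fillings whose coefficients all exceed $P_0(N)$ in absolute value. He also obtained the expansion to all orders, which we do not discuss, and the effect of fixed colors on the core curves, which agrees with (\ref{formula}). Meng, Wu, Yang and Yang \cite{MWYY} proved that for each $N$ there is a $\delta>0$ such that Conjecture \ref{VC} holds for integral fillings with $\Vol(M_{L_\bth})>\Vol(N)-\delta$. They remarked that rational and partial fillings can be treated under the same hypothesis. Both papers work near the complete structure of a fixed $N$, and neither threshold is explicit.

Theorems \ref{main} and \ref{CY} go further in three respects.
\begin{enumerate}
\item The threshold is explicit and independent of $N$.
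\item The volume need not be close to $\Vol(N)$. The difference $\Vol(N)-\Vol(X)$ is unbounded among the fillings of Theorem \ref{CY}, which include closed manifolds of arbitrarily large volume with a common lower bound on the injectivity radius (Section \ref{examples}).
\item If a component of the fundamental shadow link runs along at least $10^6$ edges of the building blocks, then \emph{every} nontrivial surgery on it is allowed. For such components this removes the assumption of large coefficients, which is singled out in \cite{MWYY} as the remaining step of the program of \cite{WY}.
\end{enumerate}
The constants have not been optimized. Short slopes are not covered at the cone angle $2\pi$, so we do not obtain Chen and Yang's conjecture for all hyperbolic $3$-manifolds.

\subsection{Outline of the proof}

As in \cite{O,WY}, we combine the Poisson Summation Formula with the saddle point method. At cone angles beyond $\pi$, some Fourier coefficients are too large and have to cancel. They do so because the quantum $6j$-symbol has a reflection symmetry up to an exponentially small error. This idea goes back to Chen and Murakami \cite{CM} and was carried out in \cite{Sh,MWYY}. Proposition \ref{block} is a version with explicit constants, which we derive from Sears' transformation and a sampling formula.

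The new difficulty is that an error in one $6j$-symbol lowers the growth rate only by a fixed amount below $\Vol(N)$, while the true growth rate may lie arbitrarily far below $\Vol(N)$. The error terms therefore cannot be bounded by their absolute values. We instead expand the invariant according to the set $B$ of blocks at which an error occurs, as in Peierls' argument in statistical mechanics. We take absolute values only in the at most $6|B|$ colors that meet $B$. In all other colors we apply the Poisson Summation Formula (Proposition \ref{computation}) and move the contour to the geometric critical point (Proposition \ref{crit}). Lemma \ref{key} shows that each block of $B$ saves more than is lost on its six colors. The proof is completed in Section \ref{pf}.

\section{Preliminaries}

We put $h=2\pi/r$ and take $r$ large. We write $\|\cdot\|$ for the maximum norm and $|\cdot|$ for the Euclidean norm. For a complex number or vector $w$ we write $w=w'+\ii w''$ with $w',w''$ real. The notation $f\lesssim g$ means that $|f|\leqslant r^Cg$ for some constant $C$ and all large $r$. Implied constants may depend on the pair $(M,L)$, but all constants given numerically are absolute. A \emph{phase} is a sequence of unit complex numbers $\omega_r$ with $\omega_r^4=\pm1+O(1/r)$, the sign being independent of $r$. Phases form a group, which contains $e^{\ii\pi r/4}$.

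\subsection{Relative Reshetikhin-Turaev invariants}\label{RRT}

We use the normalization of \cite[Section 2.1]{WY}. Let $[k]=\sin(kh)/\sin h$ and $\mu_r=2\sin h/\sqrt r$. A unit change of framing on a component of color $m$ multiplies the invariant by $q^{m(m+2)/2}$. Surgery on a component encircled by a meridian of color $\tilde m$ amounts to summing over its color $m$ with the weight $\mu_r[(m+1)(\tilde m+1)]$. The signature correction is a fixed power of $e^{-(\frac3r+\frac{r+1}4)\pi\ii}$, hence a phase.

We record a color $m$ by the coordinate $x=h(m+1)-\pi$, and denote the set of these coordinates by $X_r$. Then $h(\mathbb Z+\frac12)\cap(-\pi,\pi)$ is the disjoint union of $X_r$ and $-X_r$. Because the colors are even,
\begin{equation}\label{ST}
(-1)^{\frac m2}q^{\frac{m(m+2)}4}=\ii e^{-\frac{\ii h}4}\,e^{\frac{\ii(x^2-\pi^2)}{4h}},\qquad
\mu_r[(m+1)(\tilde m+1)]=(-1)^{\frac{r+1}2}\frac2{\sqrt r}\cos\frac{x\tilde x}h .
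\end{equation}
By \cite{DKY,BDKY} (see \cite[Proposition 1.5]{WY}), there is a constant $C>0$ independent of $r$ such that
\begin{equation}\label{TVRT}
\TV_r(M\smallsetminus L)=C\sum_{\bmm}|\RT_r(M,L,\bmm)|^2 .
\end{equation}

\subsection{Quantum $6j$-symbols and the double sine function}

For $\bz\in\mathbb C^6$ let
$$\tau_1=\tfrac{z_1+z_2+z_3}2,\quad\tau_2=\tfrac{z_1+z_5+z_6}2,\quad\tau_3=\tfrac{z_2+z_4+z_6}2,\quad\tau_4=\tfrac{z_3+z_4+z_5}2,$$
$$\eta_1=\tfrac{z_1+z_2+z_4+z_5}2,\quad\eta_2=\tfrac{z_1+z_3+z_4+z_6}2,\quad\eta_3=\tfrac{z_2+z_3+z_5+z_6}2,\quad\eta_4=0.$$
For six colors $\bmm$, put $T_i=\tau_i(\bmm)$, $Q_j=\eta_j(\bmm)$ for $j\leqslant3$, and $Q_4=r-2$. The $6j$-symbol is zero unless $Q_j\geqslant T_i$ for all $i,j$, in which case it is
$$6j(\bmm)=\ii^{-\sum m_e}\prod_{i=1}^4\Delta_i\sum_{k=\max T_i}^{\min Q_j}\frac{(-1)^k[k+1]!}{\prod_{i=1}^4[k-T_i]!\prod_{j=1}^3[Q_j-k]!}.$$
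Here $\Delta_i$ is the square root of $\prod_e[T_i-m_e]!/[T_i+1]!$, with $e$ running over the three indices in $\tau_i$, and $\sqrt{-a}=\ii\sqrt a$ for $a>0$. If $\bx\in X_r^6$ is the coordinate vector of $\bmm$, we define
\begin{equation}\label{defJ}
\cJ_r(\bx)=\frac{6j(\bmm)}{\mu_r\chi(\bmm)},\qquad\chi(\bmm)=(-1)^{\frac{r+1}2}\,\ii^{-\sum m_e}\prod_{i=1}^4\sqrt{(-1)^{T_i+\frac{r+1}2}}.
\end{equation}

Let $\Lambda(x)=-\int_0^x\log|2\sin t|\,dt$ be the Lobachevsky function. We use the same letter for its holomorphic extension from $(0,\pi)$ to the strip $0<\re x<\pi$. The regular ideal octahedron has volume $v_8=8\Lambda(\frac\pi4)=3.6638\ldots$. By \cite[Proposition 4.1]{DK}, uniformly for $0\leqslant k<r$,
\begin{equation}\label{fact}
\log\prod_{l=1}^k|2\sin(lh)|=-\frac{\Lambda(kh)}h+O(\log r).
\end{equation}
Changing a real argument of $\Lambda$ by $O(h)$ changes its value by $O(h\log r)$, which is harmless in estimates of the form $\lesssim$.

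Let $S(x)=S_b(\frac b2+\frac x{\pi b})$, where $S_b$ is the double sine function and $b=\sqrt{2/r}$. We need the following standard properties (see e.g.\ \cite[Section 2.2]{MWY}). The function $S$ is positive on $(0,\pi)$, the function $1/S$ is holomorphic for $\re x<\pi$, and
\begin{equation}\label{S1}
S(x+\tfrac h2)=2\sin x\;S(x-\tfrac h2),\qquad S(x)S(\pi-x)=1.
\end{equation}
Uniformly on compact subsets of the strip $0<\re x<\pi$,
\begin{equation}\label{S2}
\log S(x)=-\Lambda(x)/h+O(h).
\end{equation}
Iterate (\ref{S1}) from $x$ up to the interval $[2,2+h]$, and compare the resulting sum of values of the piecewise monotone function $\log|2\sin|$ with its integral. This gives
\begin{equation}\label{S3}
1/S(x)\lesssim e^{\Lambda(x)/h}\qquad\text{for }-1\leqslant x\leqslant2.
\end{equation}

\subsection{Fundamental shadow links}

We refer to \cite{CT} and \cite[Section 2.4]{WY}. Color the faces of a regular ideal octahedron black and white in a checkerboard pattern. A \emph{block} is its double along the white faces. It has four thrice-punctured spheres as boundary, and six cusp annuli, each made of two squares. A fundamental shadow link complement $N$ is a connected oriented manifold obtained from $c$ blocks by gluing the boundary spheres in pairs. Its $i$-th cusp torus is a cycle of $d_i\geqslant1$ annuli, whose common core curve is denoted by $u_i$. Filling all the $u_i$ gives the pair $(M_c,L_{\rm FSL})$, where $M_c=\#^{c+1}(S^2\times S^1)$. For $\bz\in\mathbb C^n$, we let $\bz_s\in\mathbb C^6$ list the coordinates of $\bz$ at the six annuli of the $s$-th block.

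Let $v_i$ be the preferred longitude, with $u_i\cdot v_i=1$, and let $\iota_i\in\mathbb Z$ be its number of half twists, as in \cite[Section 2.4]{WY}. In the tiling by unit squares, $u_i$ and $v_i$ are the translations by $2$ and $\iota_i+\ii d_i$. With the framings $v_i$, Costantino's formula \cite[Proposition 2.6]{WY} is
$$\RT_r(M_c,L_{\rm FSL},\bmm)=\mu_r^{-c}\prod_{i=1}^n\Big((-1)^{\frac{m_i}2}q^{\frac{m_i(m_i+2)}4}\Big)^{\iota_i}\prod_{s=1}^c6j(\bmm_s).$$
In $\prod_s\chi(\bmm_s)$, each of the $2c$ spheres contributes its square root twice. The sum of the numbers $T$ over these spheres is half the sum of all the entries of all the $\bmm_s$. Hence $\prod_s\chi(\bmm_s)=(-1)^{c(r+1)/2}$, and by (\ref{ST}) there is a phase $\omega_r$, independent of the colors, such that
\begin{equation}\label{FSL}
\RT_r(M_c,L_{\rm FSL},\bmm)=\omega_r\prod_{i=1}^ne^{\frac{\ii\iota_i(x_i^2-\pi^2)}{4h}}\prod_{s=1}^c\cJ_r(\bx_s).
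\end{equation}

Now let $M\smallsetminus L=N$. Write the meridian and the framing of $L_i$ as
$$\Upsilon_i=p_iu_i+q_iv_i,\qquad\gamma_i=\tilde p_iu_i+\tilde q_iv_i,\qquad p_i\tilde q_i-q_i\tilde p_i=1.$$
We choose the signs so that $\{1,\dots,n\}=I\sqcup J$, with $q_i>0$ for $i\in I$ and $\Upsilon_j=u_j$ for $j\in J$. The length of $\Upsilon_i$ is
\begin{equation}\label{length}
\ell_i=|\lambda_i|,\qquad\lambda_i=2p_i+\iota_iq_i+\ii\,q_id_i .
\end{equation}
In particular $\ell_i\geqslant q_id_i\geqslant d_i$ for $i\in I$.

\subsection{Hyperbolic cone manifolds}\label{cone}

Suppose $N$ has an ideal triangulation whose shapes satisfy the edge equations, are positively oriented, and depend holomorphically on the logarithmic holonomies $\HH(u_1),\dots,\HH(u_n)$ in a polydisc about $0$. Consider a point where $\HH(\Upsilon_i)=\ii\theta_i$ for all $i$, and where $\HH(u_i)=0$ whenever $\theta_i=0$. The completion at this point is a cone manifold $M_{L_\bth}$, in which the angle $0$ stands for a cusp \cite[Chapter 4]{Th}. Let $\Phi$ be the Neumann-Zagier potential function, so that $\partial\Phi/\partial\HH(u_i)=\HH(v_i)/2$ and $\Phi(0)=\ii(\Vol(N)+\ii\CS(N))$. Then
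\begin{equation}\label{VCS}
\Vol(M_{L_\bth})+\ii\CS(M_{L_\bth})=\frac\Phi\ii-\sum_i\frac{\HH(u_i)\HH(v_i)}{4\ii}+\sum_i\frac{\theta_i\HH(\gamma_i)}4\mod\ii\pi^2\mathbb Z .
\end{equation}
The real part comes from \cite{NZ} (see \cite[Section 2.2]{WY}) and holds on the whole polydisc by analyticity. The imaginary part is \cite[Definition 2.1]{WY}. By \cite{Yo,N} it is the usual Chern-Simons invariant when all the angles are $2\pi$.

For $\bz\in\mathbb C^6$ let $\mathbb G(\bz)$ be the Gram matrix of a tetrahedron with dihedral angles $z_e$, whose entries are $1$ on the diagonal and $-\cos z_e$ off it. Put $\HH(u_i)=2\ii z_i$. By \cite[Theorem 1.1]{WY3}, the adjoint twisted Reidemeister torsion of $N$ with respect to the curves $\Upsilon_i$ is
\begin{equation}\label{torsion}
\mathbb T=\pm2^{3c}\det\Big(\frac{\partial\HH(\Upsilon_i)}{\partial\HH(u_j)}\Big)\prod_{s=1}^c\sqrt{\det\mathbb G(\bz_s)},
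\end{equation}
and $\mathrm{Tor}(M)=\pm\mathbb T\big/\prod_i4\sinh^2\frac{\HH(\gamma_i)}2$ when all the angles are $2\pi$.

\section{Estimates for a single quantum $6j$-symbol}\label{single}

In this section we write $\cJ_r$ as a cut-off even holomorphic function plus a remainder, and bound the remainder explicitly for all colors. The result is Proposition \ref{block}.

For $(\bz,\xi)\in\mathbb C^6\times\mathbb C$ and $i,j\in\{1,\dots,4\}$, consider the linear forms
$$a_i=\xi+\tfrac14\textstyle\sum_ez_e-\tau_i,\qquad b_j=\eta_j-\tfrac14\sum_ez_e-\xi .$$
They satisfy
\begin{equation}\label{forms}
\sum a_i=4\xi=-\sum b_j,\qquad\sum|a_i|^2+\sum|b_j|^2=\tfrac12|\bz|^2+8|\xi|^2,\qquad\sum_{i,j}|a_i+b_j|^2=2|\bz|^2 .
\end{equation}
Define
\begin{align*}
V(\bz,\xi)&=\sum_i\Lambda(\tfrac\pi4+a_i)+\sum_j\Lambda(\tfrac\pi4+b_j)-\frac12\sum_{i,j}\Lambda(\tfrac\pi2+a_i+b_j),\\
g_r(\bz,\xi)&=\frac{\prod_{i,j}S(\frac\pi2+a_i+b_j)^{1/2}}{\prod_iS(\frac{\pi+h}4+a_i)\prod_jS(\frac{\pi+h}4+b_j)} .
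\end{align*}
This $V$ is the function of \cite[Section 4]{WY}, in affine coordinates centered at $(\pi,\dots,\pi,\frac{7\pi}4)$. Let $\mathrm D=\{\bz\in\mathbb C^6:\|\bz\|\leqslant\frac1{20}\}$.

\subsection{Convexity and upper bounds for $V$}

\begin{lemma}\label{local}
For $\bz\in\mathrm D$, the function $V(\bz,\cdot)$ has a unique critical point $\xi(\bz)$ in the disc $|\xi|\leqslant\frac1{20}$. It is holomorphic in $\bz$, real for real $\bz$, and $|\xi(\bz)|<\frac1{400}$. The function $\cV(\bz)=V(\bz,\xi(\bz))$ satisfies $\cV(0)=v_8$ and $d\cV_0=0$. Moreover,
\begin{gather}
\re V(\bz,\xi(\bz)+w)\leqslant\re\cV(\bz)-2(w')^2+6(w'')^2\qquad\text{if }|\xi(\bz)+w|\leqslant\tfrac1{20},\label{Txi}\\
\mathrm{Hess}\,\cV(\bz)+\tfrac12\mathrm{Id}\ \text{ has Euclidean operator norm at most }6\|\bz\|,\label{Hess}\\
\re\big(\cV(\bz+\bw)-\cV(\bz)-d\cV_\bz(\bw)\big)\leqslant-\tfrac1{10}|\bw'|^2+\tfrac25|\bw''|^2\qquad\text{if }\bz+\bw\in\mathrm D.\label{Tz}
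\end{gather}
\end{lemma}

\begin{proof}
On this region $|a_i|,|b_j|\leqslant\frac18$ and $|a_i+b_j|\leqslant\frac3{40}$. Since $\Lambda''=-\cot$, for $|a|\leqslant\frac18$ we have
\begin{equation}\label{cot}
|\Lambda''(\tfrac\pi4+a)+1|=\Big|\frac{2\tan a}{1+\tan a}\Big|\leqslant2.4|a|\leqslant0.3,
\end{equation}
and $|\Lambda''(\frac\pi2+a_i+b_j)|\leqslant\tan\frac3{40}<0.08$. By (\ref{forms}) and the Cauchy-Schwarz inequality, in operator norms,
$$|V_{\xi\xi}+8|\leqslant2.4,\qquad|V_{\bz\xi}|\leqslant0.6,\qquad|V_{\bz\bz}+\tfrac12\mathrm{Id}|\leqslant0.15+0.08 .$$
At $\xi=0$ we have $\sum a_i=\sum b_j=0$, so (\ref{cot}) gives $|V_\xi(\bz,0)|\leqslant1.2\cdot\frac12|\bz|^2\leqslant0.009$. Thus $\xi\mapsto\xi+V_\xi/8$ is a contraction of the disc with constant $0.3$, and its fixed point has modulus at most $0.009/5.6<\frac1{400}$. Also $dV=0$ at the origin by (\ref{forms}).

Next, $\mathrm{Hess}\,\cV=V_{\bz\bz}-V_{\bz\xi}V_{\bz\xi}^{T}/V_{\xi\xi}$ differs from $-\frac12\mathrm{Id}$ by at most $0.23+0.36/5.6<0.3$. The difference vanishes at $0$, so the Schwarz Lemma gives (\ref{Hess}). Inequalities (\ref{Txi}) and (\ref{Tz}) follow from Taylor's formula with integral remainder.
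\end{proof}

Part (1) of the next lemma is a quantitative form of the upper bound of \cite{BDKY}.

\begin{lemma}\label{real}
Let $(\bx,\xi)$ be real.
\begin{enumerate}
\item[(1)] If all $a_i,b_j\geqslant-\frac\pi4$, then $V(\bx,\xi)\leqslant v_8-\min\{\frac1{30},\frac14\|\bx\|^2\}$.
\item[(2)] If $\bx\in\mathrm D$ and all $|a_i|,|b_j|\leqslant0.9$, then $V(\bx,\xi)\leqslant v_8-\xi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sixteen numbers $W_{ij}=\frac\pi2+a_i+b_j$ are nonnegative and add up to $8\pi$.

Suppose first that all $W_{ij}\leqslant\pi$. By continuity we may assume that they lie in $(0,\pi)$. By \cite{C} (see \cite[Section 4]{WY}), $V$ is then concave in $\xi$, and its maximum is the volume of the truncated hyperideal tetrahedron with dihedral angles $|x_e|$. By the Schl\"afli formula, this volume does not decrease when five of the angles are lowered to $0$ and the largest one, $\theta=\|\bx\|$, is kept. For the angles $(\theta,0,\dots,0)$ the function $V$ is even in $\xi$, so the volume is $4\Lambda(\frac{\pi+\theta}4)+4\Lambda(\frac{\pi-\theta}4)$. This even function of $\theta$ has second derivative $-1/(2\cos\frac\theta2)\leqslant-\frac12$, so it is at most $v_8-\theta^2/4$.

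For the other case, we claim that $f(W)=2\Lambda(\frac W2)-2\Lambda(W)\leqslant0.66\,W$ on $[0,\pi]$. Indeed $f'(W)=\log(8\sin\frac W2\cos^2\frac W2)$, so $f$ is convex up to a point $W_0<\frac\pi2$ and concave after it. We have $f(\frac\pi2)=0.9159\ldots$ and $f(\frac{2\pi}3)=4\Lambda(\frac\pi3)=1.3532\ldots$. On $[W_0,\pi]$, the tangent lines at these two points give
$$f(W)\leqslant1.04\,W-0.717\qquad\text{and}\qquad f(W)\leqslant0.55\,W+0.203 .$$
Averaging with the weights $\frac29$ and $\frac79$ proves the claim on $[W_0,\pi]$. Convexity and $f(0)=0$ extend it to $[0,W_0]$.

For $W\in[0,\pi)$, the $\pi$-periodic function $\Lambda(t)+\Lambda(W-t)$ is largest at $t=W/2$, because its derivative has the sign of $\sin W\sin(W-2t)$. Let $\overline W_{ij}\in[0,\pi)$ be the residue of $W_{ij}$ modulo $\pi$. Then
$$4V=\sum_{i,j}\Big(\Lambda(\tfrac\pi4+a_i)+\Lambda(\tfrac\pi4+b_j)-2\Lambda(W_{ij})\Big)\leqslant\sum_{i,j}f(\overline W_{ij})\leqslant0.66\sum_{i,j}\overline W_{ij}.$$
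If some $W_{ij}>\pi$, then the last sum is at most $7\pi$, and $V<3.63<v_8-\frac1{30}$.

(2) For $|a|\leqslant0.9$ we have
$$\Lambda(\tfrac\pi4+a)\leqslant\Lambda(\tfrac\pi4)-\tfrac{\log2}2a-\tfrac18a^2 .$$
Indeed, for $|a|\geqslant\frac\pi4$ the left side is nonpositive and the right side is positive. On $[-\frac\pi4,\frac\pi4]$, the right side minus the left side vanishes at $0$ together with its derivative, is convex up to a positive point and concave after it, and is positive at $\frac\pi4$.

By (\ref{forms}), the first eight terms of $V$ therefore add up to at most $v_8-\frac1{16}|\bx|^2-\xi^2$. In the other sixteen terms the linear parts cancel, and the rest is at most $\frac12\cdot\frac{0.08}2\cdot2|\bx|^2\leqslant\frac1{16}|\bx|^2$.
\end{proof}

\subsection{An exact reflection identity}

For real $\bx\in\mathrm D$ let
$$\Sigma_r(\bx)=\frac1{\sqrt r}\sum_\xi g_r(\bx,\xi),$$
where the sum is over the $\xi$ with $\frac{\pi+h}4+a_4\in\{\frac h2,\frac{3h}2,\dots\}$ and $\frac{\pi+h}4+b_4>0$. We write $\check\bz=(-z_1,z_2,\dots,z_6)$. For integer colors, an identity of the kind in (2) below appears in \cite[Theorem 3.1]{MWY}. We need it with five continuous parameters.

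\begin{lemma}\label{Sears}
Let $\bx\in\mathrm D$ be real.
\begin{enumerate}
\item[(1)] If $\bx\in X_r^6$, then $\cJ_r(\bx)=\Sigma_r(\bx)$.
\item[(2)] If $\frac\pi2-\tau_4(\bx)\in h(\mathbb Z+\frac12)$, then $\Sigma_r(\check\bx)=\Sigma_r(\bx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $0<Q_j-T_i<r/2<T_i$. For $r/2<k\leqslant r-2$ the sign of $[k+1]!$ is $(-1)^{k+(r+1)/2}$, so every term of $6j(\bmm)/\chi(\bmm)$ is positive. Since $\prod_{l=1}^{r-1}|2\sin(lh)|=r$, we can express $|[k+1]!|$ and $|[T_i+1]!|$ through $[Q_4-k]!$ and $[Q_4-T_i]!$. Now use $\prod_{l=1}^k2\sin(lh)=S(kh+\frac h2)/S(\frac h2)$. The $k$-th term becomes $\frac{2\sin h}rg_r(\bx,\xi)$, where $\frac{\pi+h}4+a_4=h(k-T_4+\frac12)$. The remaining terms of $\Sigma_r$ vanish, because $1/S$ vanishes at $-\frac h2,-\frac{3h}2,\dots$.

(2) In the first term of the sum, the arguments in the denominator of $g_r$ are $A_i=\frac h2+\tau_4-\tau_i$ and $B_j=\frac\pi2+\eta_j-\tau_4$. Thus $A_4=\frac h2$, $B_4=(l+\frac12)h$ for an integer $0<l<r/2$, and $\sum_i(A_i+B_i)=2\pi+2h$. The arguments in the numerator are $W_{ij}=A_i+B_j-\frac h2$. Put $(y)_k=\prod_{j=0}^{k-1}2\sin(y+jh)$. By (\ref{S1}),
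$$P(A,B):=\sum_{k=0}^l\prod_{i=1}^4\frac1{S(A_i+kh)S(B_i-kh)}=\frac1{\prod_iS(A_i)S(B_i)}\sum_{k=0}^l\prod_{i=1}^4\frac{(\frac h2-B_i)_k}{(\frac h2+A_i)_k}.$$
The last sum is the terminating balanced series ${}_4\phi_3$ with base and argument $\mathsf q=e^{2\ii h}$, upper parameters $e^{\ii(h-2B_i)}$ for $i\leqslant4$, and lower parameters $e^{\ii(h+2A_i)}$ for $i\leqslant3$. By continuity we may take $\bx$ generic in its hyperplane, so that no denominator vanishes.

Sears' transformation \cite[(III.15)]{GR} states that if $def=abc\,\mathsf q^{1-l}$, then
$${}_4\phi_3\Big(\begin{matrix}\mathsf q^{-l},a,b,c\\d,e,f\end{matrix};\mathsf q,\mathsf q\Big)
=a^l\frac{(e/a,f/a;\mathsf q)_l}{(e,f;\mathsf q)_l}\;{}_4\phi_3\Big(\begin{matrix}\mathsf q^{-l},a,d/b,d/c\\d,\,a\mathsf q^{1-l}/e,\,a\mathsf q^{1-l}/f\end{matrix};\mathsf q,\mathsf q\Big).$$
Take $a=e^{\ii(h-2B_3)}$ and $d=e^{\ii(h+2A_3)}$. The new series has the same $A_3,A_4,B_3,B_4$, and for $i=1,2$ it has
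$$\check A_i=\pi+h-A_i-B_3-B_4,\qquad\check B_i=\pi-W_{3i}.$$
Up to exchanging the indices $1$ and $2$, these are the parameters of $\check\bx$. The factor in front is
$$\prod_{i=1,2}\frac{(A_i+B_3)_l}{(\frac h2+A_i)_l}=\prod_{i=1,2}\frac{S(A_i)}{S(\check A_i)S(W_{i3})S(W_{i4})}.$$
Since $B_i=W_{4i}$, we obtain $P(\check A,\check B)=\Omega\,P(A,B)$, where $\Omega$ is the product of $S(W_{ij})$ over the eight pairs with exactly one of $i,j$ in $\{1,2\}$. These are the eight $W_{ij}$ that involve $x_1$, and changing the sign of $x_1$ replaces them, up to order, by the numbers $\pi-W_{ij}$. So the numerator of $g_r$ is divided by $\Omega$, and $\Sigma_r$ is unchanged.
\end{proof}

\subsection{An even holomorphic approximation}

Fix a smooth even function $\psi:\mathbb R\to[0,1]$ that equals $1$ on $[-\frac1{25},\frac1{25}]$ and is supported in $(-\frac1{22},\frac1{22})$.

\begin{proposition}\label{block}
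The function $\cV$ is even in each variable. There are holomorphic functions $\widetilde\cJ_r$ and $\mathcal A$ on $\mathrm D$, even in each variable, such that $\mathcal A$ has no zeros and the following hold.
\begin{enumerate}
\item[(1)] $\widetilde\cJ_r(\bz)=\mathcal A(\bz)e^{\cV(\bz)/h}(1+O(h))$ uniformly on $\mathrm D$.
\item[(2)] For all $\bx\in X_r^6$,
$$R_r(\bx):=\cJ_r(\bx)-\widetilde\cJ_r(\bx)\prod_{e=1}^6\psi(x_e)\ \lesssim\ e^{(v_8-\frac1{3000})/h}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
For $\bz\in\mathrm D$ let
$$\mathcal I_r(\bz)=\frac1{\sqrt{2\pi h}}\int_{-1/30}^{1/30}g_r(\bz,\xi)\,d\xi .$$

{\bf Step 1.} By (\ref{S2}), $g_r=\mathcal A_0e^{V/h}(1+O(h))$, where $\mathcal A_0=\prod_i\big(4\sin(\frac\pi4+a_i)\sin(\frac\pi4+b_i)\big)^{-1/4}$. Move the path to the horizontal segment through $\xi(\bz)$. By (\ref{Txi}), the two vertical segments that this adds, on which $|w'|>0.03$ and $|w''|<\frac1{400}$, are exponentially negligible. Laplace's method gives, uniformly on $\mathrm D$,
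\begin{equation}\label{Iasy}
\mathcal I_r(\bz)=\mathcal A(\bz)e^{\cV(\bz)/h}(1+O(h)),\qquad\mathcal A(\bz)=\frac{\mathcal A_0}{\sqrt{-V_{\xi\xi}}}\Big|_{(\bz,\xi(\bz))}.
\end{equation}

{\bf Step 2.} We show that for real $\bx\in\mathrm D$,
\begin{equation}\label{SI}
\Sigma_r(\bx)-\mathcal I_r(\bx)\lesssim e^{(v_8-10^{-3})/h}.
\end{equation}
The sum runs over part of a lattice $\xi_0+h\mathbb Z$. Choose $\xi_\pm$ within $h$ of $\pm\frac1{30}$ and midway between lattice points. In every term $|a_i|,|b_j|\leqslant0.9$, because $a_4,b_4>-\frac{\pi+h}4$ and the numbers $|a_i-a_4|$, $|b_j-b_4|$, $|a_i+b_j|$ are at most $0.1$. By (\ref{S3}) and Lemma \ref{real}(2), the terms outside $[\xi_-,\xi_+]$ satisfy the required bound. So does the change in $\mathcal I_r$ when its endpoints are moved to $\xi_\pm$.

Consider the rectangle $\xi_-\leqslant\re\xi\leqslant\xi_+$, $|\im\xi|\leqslant\frac1{30}$. By the Residue Theorem, $h\sum g_r-\int g_r$ over $[\xi_-,\xi_+]$ is, up to signs, the sum of the integrals of $g_r/(1-e^{\mp2\pi\ii(\xi-\xi_0)/h})$ over the upper and lower halves of its boundary. Put $w=\xi-\xi(\bx)$. By (\ref{Txi}) and $\cV(\bx)\leqslant v_8$, these integrands are
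$$\lesssim\exp\tfrac1h\big(v_8-2(w')^2+6(w'')^2-2\pi|w''|\big)\leqslant\exp\tfrac1h\big(v_8-2(w')^2-6|w''|\big).$$
On the boundary either $|w'|>0.03$ or $|w''|=\frac1{30}$. Since $1/\sqrt r=h/\sqrt{2\pi h}$, this proves (\ref{SI}).

{\bf Step 3.} We show that for real $\bx$ with $\|\bx\|\leqslant\frac1{25}$,
\begin{equation}\label{refl}
\mathcal I_r(\bx)-\mathcal I_r(\check\bx)\lesssim e^{(v_8-10^{-3})/h}.
\end{equation}
Let $f(w)$ be the left side with $x_4$ replaced by $x_4+w$. It is holomorphic for $|w|\leqslant\frac1{100}$, and $f(w)\lesssim\exp\frac1h(v_8+\frac25(w'')^2)$ by (\ref{Iasy}) and (\ref{Tz}). By Lemma \ref{Sears}(2) and (\ref{SI}), $f$ satisfies the bound (\ref{refl}) at the points of a real lattice $w_0+2h\mathbb Z$ in this disc. We may assume that $0$ is not such a point. Integrate
$$\frac{f(w)\,e^{-100w^2/h}}w\cdot\frac{\sin(\pi w_0/2h)}{\sin(\pi(w-w_0)/2h)}$$
around the rectangle whose horizontal sides are $w''=\pm\frac1{200}$, and whose vertical sides are within $h$ of $w'=\pm\frac1{200}$ and midway between lattice points. The residue at $0$ is $-f(0)$. The residue at each of the $O(r)$ lattice points $w$ has modulus at most $|f(w)|$. On the boundary the integrand is
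$$\lesssim\exp\tfrac1h\big(v_8-100(w')^2+100.4(w'')^2-\tfrac\pi2|w''|\big)\leqslant\exp\tfrac1h\big(v_8-100(w')^2-|w''|\big)\lesssim e^{(v_8-\frac1{400})/h}.$$
This proves (\ref{refl}).

{\bf Step 4.} The function $\mathcal I_r$ has the symmetries of the tetrahedron, so (\ref{refl}) holds for every change of signs. For real $\bx$ near $0$, the numbers $\cV(\bx)$ and $\mathcal A(\bx)$ are real and $\cV(\bx)>v_8-10^{-3}$. So (\ref{Iasy}) and (\ref{refl}) show that $\cV$ and $\mathcal A$ are even in each variable there, and hence on $\mathrm D$. Let $\widetilde\cJ_r$ be the average of the $64$ functions $\mathcal I_r(\pm z_1,\dots,\pm z_6)$. Then (1) holds.

For $\|\bx\|\leqslant\frac1{25}$, (2) follows from Lemma \ref{Sears}(1), (\ref{SI}) and (\ref{refl}). Now let $\|\bx\|>\frac1{25}$. By (\ref{fact}), the $k$-th term of $\cJ_r(\bx)$ is $\lesssim e^{V/h}$, where $V$ is evaluated at the point with coordinates $x_e-h$ and $\frac\pi4+a_i=h(k-T_i)$. Lemma \ref{real}(1) applies to this point, and also to $(\bx,\xi(\bx))$ if $\bx\in\mathrm D$. So both terms of $R_r(\bx)$ are $\lesssim e^{(v_8-\frac1{2500})/h}$.
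\end{proof}

Chen and Murakami \cite[Theorem 2]{CM} showed that the leading coefficient of the $6j$-symbol has modulus $\sqrt2\,\pi r^{-3/2}(-\det\mathbb G)^{-1/4}$. As $\mu_r\sim4\pi r^{-3/2}$, this says that
\begin{equation}\label{Gram}
\mathcal A(\bz)^{-4}=-64\det\mathbb G(\bz)
\end{equation}
for real $\bz$, and hence on $\mathrm D$. We use (\ref{Gram}) only to identify the constant in (\ref{formula}).

Since $\partial_e\cV$ vanishes where $z_e=0$, (\ref{Hess}) gives
\begin{equation}\label{grad}
|\partial_e\cV(\bz)+\tfrac12z_e|\leqslant10^{-3}|z_e|\qquad\text{for }\|\bz\|\leqslant10^{-4}.
\end{equation}

\section{Computation of the relative Reshetikhin-Turaev invariants}

We now express $\RT_r(M,L,\bmm)$ through $\cJ_r$, and prove a Poisson Summation Formula that can be applied at one cusp at a time. Put $y_i=|h(m_i+1)-\pi|\in(0,\pi)$, and
\begin{align*}
G_i(z,t)&=\frac\ii{2q_i}(p_iz^2-2zt+\tilde q_it^2)+\frac{\ii\iota_i}4(z^2-\pi^2)&&\text{for }i\in I,\\
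G_j(t)&=\frac\ii2\tilde p_jt^2+\frac{\ii\iota_j}4(t^2-\pi^2)&&\text{for }j\in J.
\end{align*}
For $i\in I$ let $Y_i=\{|y_i+2\pi k|:k\in\mathbb Z\}=\{y_i<2\pi-y_i<2\pi+y_i<\cdots\}$, and give $t=|y_i+2\pi k|$ the sign $\varepsilon(t)=(-1)^k$.

\begin{proposition}\label{computation}
There are a phase $\omega_r$ and functions $K_i$ on $X_r$, depending on $m_i$ and with $|K_i|\leqslant1$, such that
\begin{equation}\label{Z}
\RT_r(M,L,\bmm)=\omega_rZ,\qquad Z=\prod_{j\in J}e^{G_j(y_j)/h}\sum_{\bx_I\in X_r^I}\ \prod_{i\in I}K_i(x_i)\prod_{s=1}^c\cJ_r(\bx_s),
\end{equation}
where $x_j$ is the coordinate of $m_j$ for $j\in J$. For every even $\phi\in C_c^\infty(-\pi,\pi)$,
\begin{equation}\label{Poisson}
\sum_{x\in X_r}K_i(x)\phi(x)=\sum_{t\in Y_i}\frac{\varepsilon(t)}{\sqrt{2\pi hq_i}}\int_{\mathbb R}\phi(x)\,e^{G_i(x,t)/h}dx .
\end{equation}
\end{proposition}

\begin{proof}
We use the classical description of the torus representation by Gaussians (compare \cite{Je}). Fix $i\in I$. A continued fraction expansion of $p_i/q_i$ gives integers $f_0,\dots,f_l$, with $f_1,\dots,f_{l-1}\geqslant2$, such that
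$$\begin{pmatrix}p_i&\tilde p_i\\q_i&\tilde q_i\end{pmatrix}=\mathsf T^{f_0}\mathsf S\,\mathsf T^{f_1}\cdots\mathsf S\,\mathsf T^{f_l},\qquad\mathsf T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\mathsf S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Give the $i$-th component of $L_{\rm FSL}$ the framing $f_0$ and attach to it a chain of unknots with framings $f_1,\dots,f_l$. The pair $(M,L)$ is obtained by surgery on all these curves except the last one of each chain, which becomes $L_i$.

Consider the operators
$$\mathcal T\phi(x)=e^{\frac{\ii x^2}{2h}}\phi(x),\qquad\mathcal F\phi(x)=\frac1{\sqrt{2\pi h}}\int_{\mathbb R}e^{-\frac{\ii xy}h}\phi(y)\,dy,$$
and for $y\in h(\mathbb Z+\frac12)$ the tempered distribution $\mathcal D_y=\sum_{k\in\mathbb Z}(-1)^k(\delta_{y+2\pi k}+\delta_{-y-2\pi k})$. Note that $\mathcal D_{-y}=\mathcal D_y$. Since $r$ and $2y/h$ are odd, $\mathcal T\mathcal D_y=e^{\ii y^2/2h}\mathcal D_y$. By the Poisson Summation Formula,
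$$\mathcal F\mathcal D_y=\frac2{\sqrt r}\sum_{x\in h(\mathbb Z+\frac12)}\cos\frac{xy}h\;\delta_x=\frac2{\sqrt r}\sum_{x\in X_r}\cos\frac{xy}h\;\mathcal D_x .$$
The second equality holds because $\cos(xy/h)$ is even, changes sign under $x\mapsto x+2\pi$, and vanishes at $\pi$. Thus $\mathcal T$ and $\mathcal F$ act on the span of the $\mathcal D_x$, $x\in X_r$. Their matrices are unitary, that of $\mathcal F$ being a real symmetric involution. By (\ref{ST}), they are the framing and surgery weights of Section \ref{RRT} up to phases.

Let $\mathcal U=e^{-\ii\pi(l-1)/4}\,\mathcal T^{f_0}\mathcal F\mathcal T^{f_1}\cdots\mathcal F\mathcal T^{f_l}$. Write $\mathcal U\mathcal D_{y_i}=\sum_{x\in X_r}K^0_i(x)\mathcal D_x$, and put $K_i(x)=K_i^0(x)e^{\ii\iota_i(x^2-\pi^2)/4h}$. Then (\ref{Z}) follows from (\ref{FSL}).

By $l-1$ Fresnel integrals, $\mathcal U$ has the kernel $(2\pi hq_i)^{-1/2}\exp\frac\ii{2hq_i}(p_ix^2-2xy+\tilde q_iy^2)$. If $\phi\in C_c^\infty(-\pi,\pi)$ is even, then $\mathcal U^{T}\phi$ is an even Schwartz function, and
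$$2\sum_{x\in X_r}K_i^0(x)\phi(x)=\langle\mathcal U\mathcal D_{y_i},\phi\rangle=\langle\mathcal D_{y_i},\mathcal U^{T}\phi\rangle=2\sum_{t\in Y_i}\varepsilon(t)\,(\mathcal U^{T}\phi)(t).$$
Applying this to $\phi(x)e^{\ii\iota_i(x^2-\pi^2)/4h}$ gives (\ref{Poisson}).
\end{proof}

\section{Relationship with the hyperbolic cone structures}

Thurston's Dehn filling theorem provides a neighborhood of the complete structure that depends on $N$. Here we construct one that does not, and locate the cone structures in it. Geometric triangulations of fundamental shadow link complements were studied by Pandey and Wong \cite{PW2}; what we need in addition is an explicit radius. Put $F(\bz)=\sum_s\cV(\bz_s)$ for $\bz\in\mathbb C^n$.

\begin{proposition}\label{geom}
The manifold $N$ has an ideal triangulation with a holomorphic family of positively oriented solutions of the edge equations, parametrized by $\|\bz\|\leqslant\frac1{40}$, such that $\HH(u_i)=2\ii z_i$. On this polydisc,
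\begin{equation}\label{NZ}
\frac\Phi\ii=2F(\bz)+\frac\ii2\sum_i\iota_i(z_i^2-\pi^2)\mod\ii\pi^2\mathbb Z,\qquad\HH(v_i)=2\partial_iF(\bz)+\ii\iota_iz_i .
\end{equation}
\end{proposition}

\begin{proof}
We first deform one block. Let the first octahedron have vertices $P_1,\dots,P_4,\infty,0$ and white faces $(\infty,P_1,P_2)$, $(\infty,P_3,P_4)$, $(0,P_2,P_3)$, $(0,P_4,P_1)$. Cut it along the axis from $0$ to $\infty$ into four tetrahedra, with shapes
$$\zeta_k=P_{k+1}/P_k=e^{2\ii(\frac\pi4+\phi_k)},\qquad\textstyle\sum_k\phi_k=0 .$$
The link of each vertex is a Euclidean quadrilateral with two white sides. At $P_1,\dots,P_4,\infty,0$, the complex ratios of these two sides are
$$\frac{1-\zeta_1}{1-\zeta_4},\quad\frac{1-\zeta_1^{-1}}{1-\zeta_2^{-1}},\quad\frac{1-\zeta_3}{1-\zeta_2},\quad\frac{1-\zeta_3^{-1}}{1-\zeta_4^{-1}},\quad\frac{\zeta_1-1}{\zeta_1\zeta_2(1-\zeta_3)},\quad\frac{\zeta_2-1}{\zeta_1\zeta_2(1-\zeta_4)}.$$
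Their logarithms form the vector $\ii\mathsf A\phi+\mathsf Bg(\phi)$. Here $g(\phi)=\log(\cos\phi+\sin\phi)$ is applied to each coordinate, and
\begin{align*}
\mathsf A\phi&=(\phi_1-\phi_4,\ \phi_2-\phi_1,\ \phi_3-\phi_2,\ \phi_4-\phi_3,\ \phi_4-\phi_2,\ \phi_3-\phi_1),\\
\mathsf B\phi&=(\phi_1-\phi_4,\ \phi_1-\phi_2,\ \phi_3-\phi_2,\ \phi_3-\phi_4,\ \phi_1-\phi_3,\ \phi_2-\phi_4).
\end{align*}
For the mirror octahedron, with parameters $\tilde\phi$, the same formulas hold with $-\ii$ in place of $\ii$. Glue the two along their white faces. The logarithmic holonomies of the suitably oriented cores of the six annuli are then the entries of
$$\mathbf H=\ii\mathsf A(\phi+\tilde\phi)+\mathsf B\big(g(\phi)-g(\tilde\phi)\big).$$

We have $\mathsf A^T\mathsf B=0$ and $\mathsf A^T\mathsf A=\mathsf B^T\mathsf B=4\Pi$, where $\Pi$ is the orthogonal projection onto the vectors with sum zero. So with $\phi=a+b$ and $\tilde\phi=a-b$, the last equation is equivalent to
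$$a=\tfrac1{8\ii}\mathsf A^T\mathbf H,\qquad b=\tfrac18\mathsf B^T\mathbf H+\Pi\Big(b-\tfrac12\big(g(a+b)-g(a-b)\big)\Big).$$
Let $\|\mathbf H\|\leqslant\frac1{20}$. Then $\|a\|$ and $\|\frac18\mathsf B^T\mathbf H\|$ are at most $\frac3{160}$. The derivative of $g$ is $\cot(\frac\pi4+\phi)$, and $\Pi$ has norm $\frac32$ for $\|\cdot\|$. By (\ref{cot}), the right side of the second equation is a contraction of $\{\|b\|\leqslant\frac1{16}\}$ with constant $0.45$. This gives positively oriented shapes that depend holomorphically on $\mathbf H$.

Do this in every block, so that each annulus of the $i$-th cusp has holonomy $2\ii z_i$ along $u_i$. The gluing maps can be taken to preserve the decomposition of each boundary sphere into two ideal triangles. The edge equations at the axes hold by construction, so it remains to check them at the three edges of each sphere.

Let $\pi\ii+\sigma_E$ be the sum of the logarithmic shapes at such an edge $E$ inside one block. A boundary circle of a cusp annulus meets two edges $E_1,E_2$. With the boundary orientation, its logarithmic holonomy is $\sigma_{E_1}+\sigma_{E_2}$, up to a universal sign. Hence the three numbers $\sigma_E$ on a sphere are determined linearly by the holonomies of its three punctures. Two annuli glued along a circle induce opposite orientations on it. So the numbers $\sigma_E$ on the two sides of a sphere are opposite, and the total at each edge is $2\pi\ii$.

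Near $0$, (\ref{NZ}) is \cite[Proposition 4.1]{WY}. It extends to the polydisc by analytic continuation.
\end{proof}

Let $\mathcal Y=\{\bt\in[0,\infty)^n:2t_i<10^{-5}\ell_i\text{ for all }i\}$. For $\bt\in\mathcal Y$ define
$$\mathcal W(\bz_I,\bt)=F(\bz)+\sum_{i\in I}G_i(z_i,t_i)+\sum_{j\in J}G_j(t_j),\qquad\text{where }z_j=t_j\text{ for }j\in J.$$
By (\ref{NZ}), for $i\in I$,
\begin{equation}\label{dW}
\frac{\partial\mathcal W}{\partial z_i}=\frac{\HH(\Upsilon_i)-2\ii t_i}{2q_i}.
\end{equation}

\begin{proposition}\label{crit}
For $\bt\in\mathcal Y$, the equations $\HH(\Upsilon_i)=2\ii t_i$, $i=1,\dots,n$, have a unique solution $\bz^*$ with $\|\bz^*\|\leqslant10^{-4}$. It is analytic in $\bt$ and defines a cone manifold $M_{L_{2\bt}}$. Write $z_i^*=\alpha_i-\ii\beta_i$.
\begin{enumerate}
\item[(1)] For $j\in J$ we have $z_j^*=t_j$. For $i\in I$,
$$|z_i^*|\leqslant1.01\,\frac{2t_i}{\ell_i},\qquad0\leqslant\beta_i\leqslant1.01\,\frac{2t_iq_id_i}{\ell_i^2},\qquad\text{and }\beta_i>0\text{ if }t_i>0.$$
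\item[(2)] The point $\bz_I^*$ is critical for $\mathcal W(\cdot,\bt)$, and the critical value $\cC(\bt)$ satisfies
$$2\cC(\bt)=\Vol(M_{L_{2\bt}})+\ii\CS(M_{L_{2\bt}})\mod\ii\pi^2\mathbb Z.$$
\item[(3)] For $i\in I$ we have $\partial\cC/\partial t_i=\HH(\gamma_i)/2$, and this number has real part $-\beta_i/q_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\rho_i(\bz)=\partial_iF(\bz)+\frac12d_iz_i$, a sum of $d_i$ terms of the form $\partial_e\cV+\frac12z_e$. By (\ref{NZ}), $\HH(\Upsilon_i)=\ii\lambda_iz_i+2q_i\rho_i(\bz)$, so the equations read
$$z_i=\big(2t_i+2\ii q_i\rho_i(\bz)\big)/\lambda_i .$$
By (\ref{Hess}) and $q_id_i\leqslant\ell_i$, the right side has Lipschitz constant at most $2\sqrt6\cdot6\cdot10^{-4}$ for $\|\cdot\|$ on $\{\|\bz\|\leqslant10^{-4}\}$. It sends $0$ to a point of norm less than $10^{-5}$. So it has a unique fixed point there, which is analytic in $\bt$. By (\ref{grad}),
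$$z_i^*=\frac{2t_i}{\lambda_i+\delta_i}\qquad\text{with }|\delta_i|\leqslant\frac{q_id_i}{500}.$$
This gives (1). In particular $z_i^*=0$ if $t_i=0$, so Proposition \ref{geom} and Section \ref{cone} provide the cone manifold.

The point is critical by (\ref{dW}). For $i\in I$ we have $\HH(v_i)=2\ii(t_i-p_iz_i^*)/q_i$ and $\HH(\gamma_i)=2\ii(\tilde q_it_i-z_i^*)/q_i$. Hence
$$-\frac{\HH(u_i)\HH(v_i)}{4\ii}+\frac{2t_i\HH(\gamma_i)}4=\frac\ii{q_i}\big(p_i(z_i^*)^2-2z_i^*t_i+\tilde q_it_i^2\big).$$
For $j\in J$ the same expression equals $\ii\tilde p_jt_j^2$. Now (2) follows from (\ref{VCS}) and (\ref{NZ}). Finally, $\partial\cC/\partial t_i=\partial_tG_i(z_i^*,t_i)=\ii(\tilde q_it_i-z_i^*)/q_i$, which is (3).
\end{proof}

\section{Asymptotics}

This section proves Theorems \ref{main} and \ref{CY}. In (\ref{Z}), substitute $\cJ_r=\widetilde\cJ_r\prod_e\psi+R_r$ in every block and expand. This gives
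$$Z=\sum_{B\subset\{1,\dots,c\}}Z_B,$$
where $Z_B$ has the factor $R_r$ at the blocks in $B$ and the factor $\widetilde\cJ_r\prod_e\psi$ at the others.

Let $I_B$ be the set of $i\in I$ whose cusp meets a block in $B$, so that $|I_B|\leqslant6|B|$. For $i\in I\smallsetminus I_B$, the summand of $Z_B$ is $K_i(x_i)\psi(x_i)^{d_i}$ times an even holomorphic function of $x_i$. So (\ref{Poisson}) applies in each of these variables. In particular, if $\by=(y_1,\dots,y_n)\in\mathcal Y$, then
\begin{equation}\label{Zempty}
Z_\emptyset=\sum_{\bt}\prod_{i\in I}\varepsilon(t_i)\,\widehat Z(\bt).
\end{equation}
Here $t_i$ runs over $Y_i$ for $i\in I$, we put $t_j=y_j$ for $j\in J$, and the Fourier coefficients are
$$\widehat Z(\bt)=\prod_{j\in J}e^{G_j(y_j)/h}\int_{\mathbb R^I}\prod_{s=1}^c\widetilde\cJ_r(\bx_s)\prod_{i\in I}\frac{\psi(x_i)^{d_i}e^{G_i(x_i,t_i)/h}}{\sqrt{2\pi hq_i}}\,d\bx_I .$$

\subsection{The key inequality}

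For $i\in I$ define the quadratic form
$$E_i(w)=d_i\Big(-\frac{(w')^2}{10}+\frac{2(w'')^2}5\Big)-\frac{\re\lambda_i}{2q_i}\,w'w''.$$

\begin{lemma}\label{key}
Let $\bt\in\mathcal Y$, with $\bz^*$ as in Proposition \ref{crit}, and let $B\subset\{1,\dots,c\}$. Suppose $t_i\leqslant\pi$ for $i\in I_B$. Let $\bz\in\mathbb C^n$ be such that $\bz_s\in\mathrm D$ for $s\notin B$ and $z_i$ is real for $i\in I_B\cup J$. Suppose also that for each $j\in J$ either $z_j=t_j$ or $t_j=0$. Then
\begin{multline*}
|B|\Big(v_8-\frac1{3000}\Big)+\sum_{s\notin B}\re\cV(\bz_s)+\sum_{i\in I\smallsetminus I_B}\re G_i(z_i,t_i)\\
\leqslant\re\cC(\bt)-3\cdot10^{-5}|B|+\sum_{i\in I\smallsetminus I_B}E_i(z_i-z_i^*).
\end{multline*}
\end{lemma}

\begin{proof}
Subtract $\re\cC(\bt)=\sum_s\re\cV(\bz_s^*)+\sum_{i\in I}\re G_i(z_i^*,t_i)$ from the left side. By (\ref{Hess}) we have $|\cV(\bz_s^*)-v_8|<10^{-7}$, so each $s\in B$ contributes at most $-\frac1{3000}+10^{-7}$.

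Put $w_i=z_i-z_i^*$. By (\ref{Tz}), a block $s\notin B$ contributes at most the sum over its six annuli $e$ of
$$\Gamma_{s,e}=\re\big(\partial_e\cV(\bz_s^*)\,w_i\big)-\tfrac1{10}(w_i')^2+\tfrac25(w_i'')^2,$$
where $i$ is the cusp containing the annulus. We collect these terms and the terms $G_i$ cusp by cusp.

{\bf Case 1: $i\in J$.} Either $w_i=0$, or $z_i^*=0$ and $w_i$ is real. By (\ref{grad}), $\Gamma_{s,e}\leqslant0$ in both situations.

{\bf Case 2: $i\in I\smallsetminus I_B$.} All $d_i$ annuli of the cusp occur. Since $\bz_I^*$ is critical, their linear terms cancel the linear term of $G_i(z_i,t_i)-G_i(z_i^*,t_i)$. As $\partial_z^2G_i=\ii\re\lambda_i/(2q_i)$, the total is $E_i(w_i)$.

{\bf Case 3: $i\in I_B$.} Here $w_i''=\beta_i$. Put $\delta=10^{-3}|z_i^*|$. By (\ref{grad}),
$$\Gamma_{s,e}\leqslant\big(\tfrac12|\alpha_i|+\delta\big)|w_i'|-\tfrac1{10}(w_i')^2-\tfrac1{10}\beta_i^2+\delta\beta_i\leqslant\tfrac52\big(\tfrac12|\alpha_i|+\delta\big)^2+\delta\beta_i\leqslant\tfrac58\alpha_i^2+0.004|z_i^*|^2,$$
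and there are at most $d_i$ such terms. The numbers $G_i(\alpha_i,t_i)$ and $\partial_z^2G_i$ are purely imaginary, and $\partial_zG_i(z_i^*,t_i)=-\partial_iF(\bz^*)$. Expanding $G_i(\alpha_i,t_i)$ about $z_i^*$ and using (\ref{grad}) again, we get
$$-\re G_i(z_i^*,t_i)=-\re\big(\ii\beta_i\,\partial_iF(\bz^*)\big)\leqslant d_i\big(\tfrac12\beta_i^2+0.001|z_i^*|^2\big).$$
By $d_i\leqslant\ell_i$ and Proposition \ref{crit}(1), the total for this cusp is at most
$$0.63\,d_i|z_i^*|^2\leqslant0.63\cdot1.01^2\cdot2t_i\cdot\frac{2t_i}{\ell_i}\leqslant0.63\cdot1.01^2\cdot2\pi\cdot10^{-5}<5\cdot10^{-5}.$$

The lemma follows, since $|I_B|\leqslant6|B|$ and $-\frac1{3000}+10^{-7}+6\cdot5\cdot10^{-5}<-3\cdot10^{-5}$.
\end{proof}

\subsection{Deformation of the contours}\label{contours}

Fix $i\in I$. Let $\psi_i=\psi^{d_i}$, and extend it to $\mathbb C$ by $\Psi_i(x+\ii y)=\psi_i(x)+\ii y\,\partial_x\psi_i(x)$. Then $\bar\partial\Psi_i=\frac\ii2y\,\partial_x^2\psi_i(x)$. Let $0\leqslant\beta\leqslant10^{-2}$. By Stokes' Theorem there is a complex measure $\nu_{i,\beta}$ such that
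$$\int_{\mathbb R}\psi_if\,dx=\int f\,d\nu_{i,\beta}$$
for every $f$ holomorphic on $|z|\leqslant\frac1{20}$. This measure has two parts. On the \emph{top} $\{|\re z|\leqslant\frac1{22},\ \im z=-\beta\}$ it is $\Psi_i\,dz$. On the \emph{side} $\{\frac1{25}\leqslant|\re z|\leqslant\frac1{22},\ -\beta\leqslant\im z\leqslant0\}$ it has area density $O(|\im z|)$.

\begin{lemma}\label{top}
There are $C_0,\epsilon_0>0$, depending only on $(M,L)$, with the following property. For $\bt\in\mathcal Y$, $0\leqslant\epsilon\leqslant\epsilon_0$, $\beta=\beta_i+\epsilon$ and $w=z-z_i^*$,
$$E_i(w)\leqslant-\tfrac1{20}(w')^2+C_0\epsilon^2\ \text{ on the top},\qquad E_i(w)\leqslant-10^{-4}\ \text{ on the side}.$$
\end{lemma}

\begin{proof}
On the top $w''=-\epsilon$, and we complete the square. On the side $0.039\leqslant|w'|\leqslant0.05$ and $-\epsilon\leqslant w''\leqslant\beta_i\leqslant10^{-4}$. By Proposition \ref{crit}(1), $|\re\lambda_i|\beta_i/(2q_i)\leqslant10^{-5}d_i$. So for $0\leqslant w''\leqslant\beta_i$,
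$$E_i(w)\leqslant d_i\big(-\tfrac1{10}(w')^2+10^{-5}|w'|+10^{-8}\big)<-1.5\cdot10^{-4}.$$
The range $-\epsilon_0\leqslant w''\leqslant0$ follows by continuity if $\epsilon_0$ is small.
\end{proof}

To sum over the frequencies, we use
\begin{equation}\label{freq}
\re G_i(z,t)=\re G_i(z,y_i)+(t-y_i)\im z/q_i .
\end{equation}
The set $Y_i$ consists of two arithmetic progressions of step $2\pi$, and its least element is $y_i$. So $\sum_{t\in Y_i}e^{(t-y_i)\im z/(q_ih)}=O(1/|\im z|)$ for $-1\leqslant\im z<0$, and on the side this is compensated by the density.

Now let $\bt\in\mathcal Y$ have $t_i=y_i$, and fix $0<\epsilon\leqslant\epsilon_0$ and $a\geqslant0$. Lemma \ref{top} gives, uniformly in the colors,
\begin{equation}\label{modes}
\sum_{\substack{t\in Y_i\\t\geqslant y_i+a}}\int e^{\frac1h\left(E_i(z-z_i^*)+(t-y_i)\im z/q_i\right)}\,|d\nu_{i,\beta_i+\epsilon}|=O\Big(e^{(C_0\epsilon^2-a\epsilon/q_i)/h}+e^{-10^{-4}/h}\Big).
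\end{equation}

\subsection{Asymptotics of the leading Fourier coefficients}

In this subsection and the next, $\bmm=\bmm^{(r)}$ is as in Theorem \ref{main}, so that $\by\to\bth/2\in\mathcal Y$. Let $I_0=\{i:\theta_i=2\pi\}$. By (\ref{hyp}), $I_0\subset I$. We call an index $\bt$ in (\ref{Zempty}) \emph{leading} if $t_i\in\{y_i,2\pi-y_i\}$ for $i\in I_0$ and $t_i=y_i$ otherwise. The leading indices converge to $\bth/2$, so they lie in $\mathcal Y$ for large $r$.

\begin{proposition}\label{leading}
The value $\mathbb T(\bt)$ of (\ref{torsion}) at $\bz^*$ does not vanish on $\mathcal Y$. For a continuous choice of its square root, there is an eighth root of unity $\omega$ such that for all leading $\bt$,
$$\widehat Z(\bt)=\frac\omega{\sqrt{\mathbb T(\bt)}}\,e^{\cC(\bt)/h}\big(1+O(h)\big).$$
\end{proposition}

\begin{proof}
Replace each $\psi_i\,dx_i$ by $d\nu_{i,\beta_i}$. By Proposition \ref{block}(1), the integrand, including the factors indexed by $J$, is
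$$\prod_{i\in I}(2\pi hq_i)^{-1/2}\prod_s\mathcal A(\bz_s)\,e^{\mathcal W(\bz_I,\bt)/h}(1+O(h)).$$
Apply Lemma \ref{key} with $B=\emptyset$ and Lemma \ref{top} with $\epsilon=0$. Wherever some variable lies on its side, $\re\mathcal W\leqslant\re\cC(\bt)-10^{-4}$. The product of the tops passes through the critical point $\bz_I^*$, near which all $\Psi_i=1$, and on it
$$\re\mathcal W\leqslant\re\cC(\bt)-\tfrac1{20}|\bz_I-\bz_I^*|^2.$$
In particular, $\mathrm{Hess}\,\mathcal W$ at $\bz_I^*$ has negative definite real part, and is therefore nonsingular. Laplace's method gives, uniformly in $\bt$,
$$\widehat Z(\bt)=\frac{\prod_s\mathcal A(\bz_s^*)}{\sqrt{\det(-\mathrm{Hess}\,\mathcal W)\prod_{i\in I}q_i}}\;e^{\cC(\bt)/h}\big(1+O(h)\big).$$
By (\ref{dW}), $q_i\,\partial_i\partial_k\mathcal W=\ii\,\partial\HH(\Upsilon_i)/\partial\HH(u_k)$ for $i,k\in I$. Since $\Upsilon_j=u_j$ for $j\in J$, the Jacobian determinant in (\ref{torsion}) equals its $I\times I$ minor. The result now follows from (\ref{Gram}).
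\end{proof}

\subsection{Estimate of the other Fourier coefficients}

\begin{proposition}\label{other}
There is a $\delta>0$ such that the sum of $|\widehat Z(\bt)|$ over all non-leading $\bt$ is $\lesssim e^{(\re\cC(\by)-\delta)/h}$.
\end{proposition}

\begin{proof}
There is an $a>0$, independent of large $r$, such that every non-leading $\bt$ has $t_k\geqslant y_k+a$ for some $k\in I$. Fix $k$, and consider the sum over these $\bt$. Use the critical point attached to $\by$ and the measures $\nu_{i,\beta_i+\epsilon}$. By (\ref{freq}) and Lemma \ref{key} with $B=\emptyset$, the sum is $\lesssim e^{\re\cC(\by)/h}$ times a product of sums as in (\ref{modes}), with the given $a$ at $k$ and with $a=0$ elsewhere. This product is
$$O\Big(e^{nC_0\epsilon^2/h}\big(e^{-a\epsilon/(q_kh)}+e^{-10^{-4}/h}\big)\Big),$$
which is exponentially small once $\epsilon>0$ is small enough.
\end{proof}

\subsection{Estimate of the error terms}

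Here the colors are arbitrary.

\begin{proposition}\label{error}
Suppose $\bt\in\mathcal Y$ has $t_i=y_i$ for $i\in I$ and $t_j\in\{0,y_j\}$ for $j\in J$. Then for every $B$ and every fixed $0<\epsilon\leqslant\epsilon_0$, uniformly in the colors,
$$Z_B\lesssim\exp\tfrac1h\big(\re\cC(\bt)-3\cdot10^{-5}|B|+nC_0\epsilon^2\big).$$
\end{proposition}

\begin{proof}
Fix $x_i\in X_r$ for $i\in I_B$. There are at most $r^n$ choices, and $|K_i(x_i)|\leqslant1$. This fixes $\bx_s$ for all $s\in B$, and we bound $R_r(\bx_s)$ by Proposition \ref{block}(2). We may assume that the fixed coordinates occurring in blocks outside $B$ lie in the support of $\psi$. In those blocks we may replace $x_j$ by $y_j=|x_j|$ for $j\in J$, by evenness.

In each variable $x_i$ with $i\in I\smallsetminus I_B$, apply (\ref{Poisson}) and pass to the measure $\nu_{i,\beta_i+\epsilon}$. Then take absolute values. By Proposition \ref{block}(1), (\ref{freq}) and Lemma \ref{key}, the result is $\lesssim\exp\frac1h(\re\cC(\bt)-3\cdot10^{-5}|B|)$ times a product of at most $n$ sums as in (\ref{modes}) with $a=0$. Each of these is $O(e^{C_0\epsilon^2/h})$.
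\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{CY}}\label{pf}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{crit}, applied along the segment from $0$ to $\bth/2$, deforms the complete structure to $M_{L_\bth}$. Applied at $\by$, it gives $M^{(r)}$.

Use Proposition \ref{error} with $\bt=\by$ and $nC_0\epsilon^2<10^{-5}$. It shows that the terms $Z_B$ with $B\neq\emptyset$ are exponentially smaller than $e^{\re\cC(\by)/h}$. By Proposition \ref{other}, so is the sum of the non-leading terms in (\ref{Zempty}).

It remains to add up the leading terms. Since $\pi-y_i=h\kappa_i$, they are indexed by the subsets $U\subset I_0$. The index $\bt^U$ is obtained from $\by$ by adding $2h\kappa_i$ to the $i$-th coordinate for each $i\in U$, and its sign is $(-1)^{|U|}$. Put $\kappa=\sum_{i\in U}\kappa_i$, so that $h\kappa\to0$. By Proposition \ref{crit}(3),
$$\frac{\cC(\bt^U)-\cC(\by)}h=\sum_{i\in U}\kappa_i\HH(\gamma_i)+O(h\kappa^2),\qquad\frac{\mathbb T(\bt^U)}{\mathbb T(\by)}=1+O(h\kappa).$$
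By Proposition \ref{crit}(1) and (3), there is a $c_0>0$ such that $\re\HH(\gamma_i)\leqslant-c_0$ for $i\in I_0$ and large $r$. So Proposition \ref{leading} gives
$$\frac{\widehat Z(\bt^U)}{\widehat Z(\by)}=\prod_{i\in U}e^{\kappa_i\HH(\gamma_i)}+O\big(h\kappa^2e^{-c_0\kappa/2}\big)=\prod_{i\in U}e^{\kappa_i\HH(\gamma_i)}+O(h).$$
Therefore
$$Z=\widehat Z(\by)\Big(\prod_{i\in I_0}\big(1-e^{\kappa_i\HH(\gamma_i)}\big)+O(h)\Big).$$
Each factor of the product has modulus between $1-e^{-c_0}$ and $2$. Formula (\ref{formula}) now follows from Propositions \ref{computation}, \ref{leading} and \ref{crit}(2), after moving a factor $1+O(1/r)$ from the phase into the error term. Conjecture \ref{VC} follows because $\cC$ and $\mathbb T$ are continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
Let $I$ be the set of filled cusps. The filling slopes differ from the $u_i$, which have length $2$. Fill the remaining cusps along the $u_j$ to get a closed manifold $M$, and let $L$ be the union of all the cores, with any framing. The angles $\theta_i=2\pi$ for $i\in I$ and $\theta_j=0$ for $j\in J$ satisfy (\ref{hyp}), so $X=M_{L_\bth}$ is complete and hyperbolic.

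Components of color $0$ may be erased. So by (\ref{TVRT}), $\TV_r(X)$ is a constant multiple of
$$\sum_{\bmm_J}|\RT_r(M,L,(\mathbf 0,\bmm_J))|^2.$$
Choosing $m_j$ within $1$ of $r/2$, Theorem \ref{main} gives $\liminf_r h\log\TV_r(X)\geqslant\Vol(X)$. For the upper bound, apply Proposition \ref{error} to every $\bmm_J$ and every $B$, with $t_i=\pi-h$ for $i\in I$ and $t_j=0$ for $j\in J$. This gives $\limsup_r h\log\TV_r(X)\leqslant\Vol(X)+2nC_0\epsilon^2$, and $\epsilon$ can be taken arbitrarily small.

If $X$ is closed, take $\bmm=\mathbf 0$ in (\ref{formula}). Then $\kappa_i=1$, and by Proposition \ref{crit}(3),
$$\frac{\cC(\by)}h=\frac{\cC(\pi,\dots,\pi)}h-\frac12\sum_i\HH(\gamma_i)+O(h).$$
The coefficient becomes $\omega_r\mathbb T^{-1/2}\prod_i\big(-2\sinh\frac{\HH(\gamma_i)}2\big)$, which is $\omega_r\mathrm{Tor}(X)^{-1/2}$ up to a fourth root of unity and a factor $1+O(h)$.
\end{proof}

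\section{Some concrete examples}\label{examples}

We describe two classes of manifolds for which the hypothesis of Theorem \ref{CY} can be read off from a diagram or a triangulation. Each class involves infinitely many fundamental shadow links, so the uniformity of the bound is essential.

\begin{theorem}\label{links}
Let $K\subset S^3$ be a link with a diagram in which every twist region has at least $10^6$ crossings. Suppose that encircling every twist region by a belt produces a twisted octahedral fully augmented link, in the sense of \cite[Section 6]{WY}. Then
$$\lim_{r\to\infty}\frac{2\pi}r\log\TV_r(S^3\smallsetminus K)=\Vol(S^3\smallsetminus K).$$
In particular, this holds for the two-bridge link with continued fraction $[c_1,\dots,c_k]$ whenever $k\geqslant2$ and all $c_i\geqslant10^6$.
\end{theorem}

\begin{proof}
By \cite[Proposition 6.2]{WY} and its proof, the complement of the augmented link is a fundamental shadow link complement in which the longitude of each belt is the curve $u_i$. Filling the meridians of the belts gives $S^3\smallsetminus K$.

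By \cite[Section 2]{FP}, the cusp torus of a belt around $c_i$ crossings is made of two rectangles with side vectors $\mathsf s\perp\mathsf w$. The longitude is $2\mathsf s$ and the meridian is $\mathsf w\pm c_i\mathsf s$. Since $u_i$ has length $2$, the meridian is longer than $c_i$, and Theorem \ref{CY} applies.

The augmentation of a two-bridge link with $k$ twist regions has volume $2(k-1)v_8$ \cite[Appendix B]{GF}. Among the fully augmented links with $k$ belts, this value characterizes the octahedral ones \cite[Section 3]{Pu}.
\end{proof}

Meng, Wu and Yang \cite{MWY} proved Chen and Yang's conjecture for the manifolds with totally geodesic boundary that have an ideal triangulation with a single edge, with no restriction on its valence. The next result requires large valences, but allows any number of edges.

\begin{theorem}\label{boundary}
Let $X$ be a compact connected orientable $3$-manifold with an ideal triangulation in which every edge has valence at least $10^6$. Then $X$ is hyperbolic with totally geodesic boundary, and
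$$\lim_{r\to\infty}\frac{2\pi}r\log|\TV_r(X)|=\Vol(X).$$
The same holds for every connected finite cover of $X$.
\end{theorem}

\begin{proof}
Let $DX$ be the double of $X$, and let $L$ be the link formed by the doubled edges. A truncated tetrahedron with its six edges removed is an ideal octahedron. Color its triangles of truncation white. Its double in $DX$ is then a block, so $DX\smallsetminus L$ is a fundamental shadow link complement. The meridian of a doubled edge of valence $d$ runs along a closed straight row of $d$ unit squares, so it has length $d$.

Thus Theorem \ref{CY} applies to $DX$. By Mostow rigidity, $X$ is hyperbolic with totally geodesic boundary and $\Vol(DX)=2\Vol(X)$. By \cite[Theorem 1.2]{Ya}, $|\TV_r(X)|$ is $|\RT_r(DX)|$ times a positive constant and a fixed power of $\mu_r$, which gives the limit. A lifted triangulation has the same valences, which gives the last statement.
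\end{proof}

Such manifolds exist, since for every $k\geqslant2$ there are one-edge triangulations with $k$ tetrahedra \cite{FMP}, whose edge has valence $6k$. Fix one with $6k\geqslant10^6$. It has positive first Betti number, so it has connected covers $\widetilde X$ of every degree. The closed manifolds $D\widetilde X$ satisfy the hypothesis of Theorem \ref{CY} and cover $DX$, so their injectivity radii are bounded below. Both their volume and the volume lost in the filling are proportional to the degree.

\end{document}
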